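\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Iso}{{\rm Isom}}
\newcommand{\id}{{\rm id}}
\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\matRP}{\mathbb{RP}}
\newcommand{\matCP}{\mathbb{CP}}
\newcommand{\dual}{\mathscr{D}}

\title{Four-manifolds as quotients of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed connected smooth four-manifold, orientable or not, is PL homeomorphic to the quotient of $\matH^4$ by a cocompact lattice. This answers a question of Gromov in dimension four.

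All these lattices lie in a single arithmetic group, generated by the reflections in the facets of a dodecahedral prism. The subgroups of the same group also yield every orientable open four-manifold with one end, and in particular every exotic $\matR^4$.
\end{abstract}

\maketitle

\section*{Introduction}
When a discrete group $\Gamma<\Iso(\matH^n)$ has torsion, the quotient space $\matH^n/\Gamma$ may still be a manifold, and this manifold need not be aspherical: the double of a compact Coxeter polytope, for instance, is a sphere. M.~Gromov \cite{Gr} asked whether \emph{every} closed smooth $n$-manifold is PL homeomorphic to such a quotient, that is, to the underlying space of a hyperbolic orbifold. D.~Panov and A.~Petrunin \cite[Section 2]{PP} proposed a stronger version of the question, in which all the groups $\Gamma$ must be finite-index subgroups of one lattice, depending only on $n$.

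Both questions have a positive answer for surfaces. They also have one for orientable $3$-manifolds, by a theorem of H.~Hilden, M.~Lozano, J.~Montesinos and W.~Whitten \cite{HLMW}: their \emph{universal group} is the orbifold group of the Borromean rings with index four.

Much less was known in dimension four. Panov and Petrunin realised every finitely presented group as $\pi_1(\matH^4/\Gamma)$, allowing the quotient to have singular points modelled on the cone over $\matRP^3$. A.~Gaifullin \cite{Ga} proved that every closed oriented four-manifold receives a map of non-zero degree from a hyperbolic one. More recently, M.~Stover \cite{St} realised $\matCP^2$ as a quotient of $\matH^4$, and asked whether the same can be done for every closed simply connected four-manifold \cite[Question 1.3]{St}. F.~Lin and B.~Martelli \cite{LM} then realised infinitely many symplectic four-manifolds.

We answer here the questions of Gromov and of Panov and Petrunin for $n=4$, and hence that of Stover for smooth manifolds. Throughout the paper, four-manifolds are connected and have no boundary.

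\begin{teo} \label{main:teo}
There is a cocompact arithmetic lattice $U<\Iso(\matH^4)$ such that every closed smooth four-manifold is PL homeomorphic to $\matH^4/\Gamma$ for some finite-index subgroup $\Gamma<U$.
\end{teo}

Smoothness cannot be dropped, because $\matH^4/\Gamma$ is triangulated and triangulated four-manifolds are smoothable. We note two consequences.

\begin{cor} \label{finite:cor}
Every closed smooth four-manifold is PL homeomorphic to the quotient of a closed orientable hyperbolic four-manifold by a finite group of isometries.
\end{cor}

\begin{cor} \label{exotic:cor}
There are infinitely many commensurable cocompact lattices whose quotients $\matH^4/\Gamma$ are homeomorphic, but pairwise non-diffeomorphic, four-manifolds.
\end{cor}

The same method applies to some non-compact manifolds.

\begin{teo} \label{open:teo}
Every orientable open smooth four-manifold with one end is PL homeomorphic to $\matH^4/\Gamma$ for some subgroup $\Gamma<U$. In particular, this holds for every exotic $\matR^4$.
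\end{teo}

Our starting point is an idea of A.~Kolpakov and B.~Martelli \cite{KM}, which has a three-dimensional precursor in \cite{CFMP}. They colour the facets of a hyperbolic polytope and assemble some copies of it into a block that imitates a Euclidean cell, the hypercube. Substituting the block for each cell turns a cubulation into a hyperbolic manifold, whose geometry is read off from the cycles of $2$-faces. Their substitution changes the topology of the space, and we look for one that does not.

Our block is a compact hyperbolic prism $P$ over the dodecahedron, with dihedral angles $\frac\pi2$ and $\frac\pi3$, and $U$ is its reflection group. Once its facets are suitably coloured, $P$ imitates a Euclidean Coxeter simplex, and $192$ copies of $P$ imitate the Euclidean $24$-cell. We thus tessellate $\matR^4$ by copies of $P$. This tessellation contains a periodic $2$-complex $K$ around which the total angle is only $\pi$, so that a covering may branch with order two along $K$ and still be a hyperbolic orbifold.

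The main point is that $K$ is very rich: every locally flat surface in $\matR^4$, however knotted and whatever its normal Euler number, can be moved inside $K$. We prove this by approximating the surface in the $2$-skeleton of the tessellation of $\matR^4$ by $24$-cells, and then pushing it off the triangles, the edges and the vertices, in this order. The argument also works in suitable quotients of $\matR^4$ homeomorphic to $S^4$ and $\matRP^4$.

We conclude by representing four-manifolds as branched coverings, as was done in \cite{HLMW} in dimension three. For this we use theorems of M.~Iori and R.~Piergallini \cite{IP} and of Piergallini and D.~Zuddas \cite{PZ}. The non-orientable case relies on the recent preprint of V.~Bais, Piergallini and Zuddas \cite{BPZ}. We have nothing to say about Gromov's question for $n\geqslant 5$.

\subsection*{Structure of the paper}
Section \ref{block:section} describes the prism $P$ and the complex $K$. In Section \ref{tess:section} we pass from tessellations to subgroups of $U$. In Section \ref{surf:section} we move surfaces into $K$, and in Section \ref{four:section} we deduce the results stated above.

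\section{The building block} \label{block:section}
We describe a hyperbolic prism, a Euclidean simplex, and a homeomorphism between them. A two-dimensional face of a four-dimensional polytope is called a \emph{ridge}.

\subsection{The dodecahedral prism}
Define $r,h>0$ by $r^2=1/\sqrt5$ and $h^2=\sqrt5-2$. Let $D\subset\matR^3$ be a regular dodecahedron centred at the origin with inradius $r$, and set
$$P=D\times[0,h]\subset\matR^4.$$
The squared circumradius of $D$ is $(15-6\sqrt5)r^2=3\sqrt5-6$. The points of $P$ thus have squared norm at most $4\sqrt5-8<1$, and $P$ is a compact polytope in the Klein model of $\matH^4$. It has a \emph{bottom} facet $D\times0$, a \emph{top} facet $D\times h$, and twelve \emph{lateral} facets.

\begin{prop}
The dihedral angles of $P$ are $\frac\pi3$ along the top facet, and $\frac\pi2$ elsewhere.
\end{prop}
\begin{proof}
Let $u,u'$ be unit vectors. In the Klein model, the half-spaces $x\cdot u\leqslant a$ and $x\cdot u'\leqslant a'$ meet at an angle $\theta$ with
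$$\cos\theta=\frac{aa'-u\cdot u'}{\sqrt{(1-a^2)(1-a'^2)}}.$$
For two adjacent lateral facets we have $u\cdot u'=1/\sqrt5=aa'$. For a lateral facet and the bottom we have $u\cdot u'=0=aa'$. For a lateral facet and the top, $\cos\theta$ is positive and
$$\cos^2\theta=\frac{r^2}{1-r^2}\cdot\frac{h^2}{1-h^2}=\frac1{\sqrt5-1}\cdot\frac{\sqrt5-1}4=\frac14. \qedhere$$
\end{proof}

Let $U$ be the group generated by the reflections in the $14$ facets of $P$. It is a cocompact lattice with fundamental domain $P$. The symmetry planes of $D$ cut $P$ into $120$ simplicial Coxeter prisms, of the kind classified in \cite{Ka}.

\begin{prop} \label{arith:prop}
The lattice $U$ is arithmetic.
\end{prop}
\begin{proof}
We apply Vinberg's criterion \cite{Vi}. The off-diagonal entries of twice the Gram matrix of $P$ are
$$0,\quad -1,\quad -(1+\sqrt5),\quad -(3+\sqrt5),\quad -\sqrt{3+\sqrt5}.$$
The last one occurs only between the top and the bottom, and the bottom is orthogonal to all the lateral facets. Hence the cyclic products are algebraic integers, and they generate $\matQ(\sqrt5)$.

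Put $s=r^2/(1-r^2)=(1+\sqrt5)/4$. The unit normals of the top and lateral facets span over $\matQ(\sqrt5)$ the quadratic space
$$\langle-s\rangle\oplus(1+s)I\oplus\big\langle(3+\sqrt5)/4\big\rangle,$$
where $I$ is the totally positive form spanned by the Euclidean unit normals of $D$. The Galois conjugate of $s$ lies in $(-1,0)$, so the conjugate form is positive definite.
\end{proof}

\subsection{The Euclidean simplex and the $24$-cell}
Consider the simplex
$$A=\{y\in\matR^4\ :\ y_1\leqslant1,\quad y_2,y_3,y_4\geqslant0,\quad y_2+y_3+y_4\leqslant y_1\}.$$
Its vertices are $o=0$, $q=e_1$, and the three points $e_1+e_i$ with $i=2,3,4$, which span a triangle $T$. We colour the facet $o*T$ in red, the facet $q*T$ in green, and the three facets containing the edge $oq$ in blue. The dihedral angles are $\frac\pi3$ along the red facet and $\frac\pi2$ elsewhere. The reflection group $W$ of $A$ is thus the affine Weyl group $\widetilde D_4$. It contains the reflections in all the hyperplanes $y_i\in\matZ$.

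We recall some classical facts \cite{Co}. The $192$ copies of $A$ around $o$ form a regular $24$-cell, whose vertices are the permutations of $(\pm1,\pm1,0,0)$. Its translates under the lattice
$$\Lambda=2\matZ^4\cup\big(2\matZ^4+(1,1,1,1)\big)$$
form the regular tessellation $\{3,4,3,3\}$ of $\matR^4$. We denote its $3$-skeleton by $Y$ and its $2$-skeleton by $Y^2$. The complex $Y$ is made of regular octahedra, each consisting of eight copies of the green facet $q*T$, and $Y^2$ is made of copies of $T$.

The link $L_v$ of a vertex $v$ in $Y$ is the $2$-skeleton of a hypercube, with one square for each octahedron containing $v$. The link of an edge is the complete graph on four vertices. In particular, \emph{two triangles with a common edge lie in exactly one common octahedron}.

The dual tessellation $\dual=\{3,3,4,3\}$ has vertex set $\Lambda$. The $24$ edges at a vertex are given by the vectors $\pm2e_i$ and $(\pm1,\pm1,\pm1,\pm1)$. The $4$-cells of $\dual$ are regular cross-polytopes of diameter $2\sqrt2$, centred at the vertices of $Y$. The two tessellations have the same barycentric subdivision.

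\subsection{The prism as a simplex}
Choose a vertex of $D$. The faces of $D$ come in four layers of three, according to their distance from this vertex. Fix a PL homeomorphism $\psi\colon D\to o*T$ that sends the three faces of the first layer to the three triangles containing $o$.

The other nine pentagons subdivide $T$. Those of the second layer sit at the corners of $T$, those of the third layer lie along the middle of its sides, and the fourth layer forms a disc in the interior of $T$. We call these $3+3+1$ discs the \emph{regions} of $T$. There is one region for each vertex, one for each edge, and one for $T$ itself. Two regions meet if and only if the corresponding faces are incident, and then they meet in an arc. In other words, they form the usual handle decomposition of a triangle.

Cut the green facet $q*T$ with the plane parallel to $T$ halfway to $q$. We get a \emph{collar} $T\times[0,1]$, where $T\times0=T$ and the segments $x\times[0,1]$ point towards $q$, and a small tetrahedron $q*(T\times1)$.

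\begin{prop} \label{phi:prop}
There is a PL homeomorphism $\varphi\colon P\to A$ that sends
\begin{itemize}
\item the top facet onto the red facet;
\item the three lateral facets over the first layer onto the blue facets;
\item the lateral facet over any other pentagon $f$ onto $\psi(f)\times[0,1]$;
\item the bottom facet onto the small tetrahedron.
\end{itemize}
\end{prop}
\begin{proof}
Use $\psi$ on the top facet. On the bottom facet use $\psi$ again, with $q*(T\times1)$ in place of $o*T$. Extend this map, face by face, over the nine lateral facets of the third item. What is left of $\partial P$ consists of three facets arranged around a vertical edge, and what is left of $\partial A$ consists of the three blue facets arranged around $oq$. Extend by coning over this edge, the three ridges containing it, the three facets, and finally the interior of $P$.
\end{proof}

From now on we identify $P$ with $A$ via $\varphi$. The prism has one red, three blue and ten green facets, and its ridges are of two kinds. A ridge between two green facets has angle $\frac\pi2$, and its interior lies in the interior of the green facet of $A$: we call it a \emph{green ridge}. Every other ridge of $P$ is contained in a ridge of $A$ \emph{with the same dihedral angle}.

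\subsection{The complex $K$}
Each triangle of $Y^2$ is identified with $T$ by the projection $\matR^4\to\matR^4/W=A$, and is hence divided into regions. Given a vertex, edge or triangle $c$ of $Y^2$, let $R(c)\subset Y^2$ be the union of the regions that correspond to $c$ in all the triangles containing $c$.

In an octahedron $O$ of $Y$, the eight collars form a collar $\partial O\times[0,1]$. If $c\subset O$, then $R(c)\cap\partial O$ is a disc, and we define the \emph{brick}
$$b(c,O)=\big(R(c)\cap\partial O\big)\times[0,1]\subset O.$$
This is a PL $3$-ball, which meets $Y^2$ in its \emph{base} $R(c)\cap\partial O$.

\begin{defn}
The complex $K\subset\matR^4$ is the closure of the union of the sets $\partial b(c,O)\setminus Y^2$, taken over all the bricks.
\end{defn}

By Proposition \ref{phi:prop}, the complex $K$ is a $W$-invariant union of copies of green ridges.

\section{Tessellations} \label{tess:section}
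We now replace Euclidean simplices with hyperbolic prisms, and determine when the result is a quotient of $\matH^4$.

\subsection{The construction}
A \emph{$P$-tessellation} of a PL four-manifold $M$ is a locally finite decomposition into PL cells, together with a PL map $M\to P$ that sends each closed cell homeomorphically onto a face of $P$. We call the $4$-cells \emph{chambers}.

The chambers around a $2$-cell form a cycle. It has even length $2d$, because consecutive chambers are glued alternately along the two facets of $P$ that contain the corresponding ridge. Let $\frac\pi m$ be the angle of $P$ at that ridge. The tessellation is \emph{admissible} if $d$ divides $m$ for every $2$-cell.

\begin{prop} \label{admissible:prop}
If $M$ has an admissible $P$-tessellation, then it is PL homeomorphic to $\matH^4/\Gamma$ for a subgroup $\Gamma<U$ whose index is the number of chambers.
\end{prop}
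\begin{proof}
The group $U$ has a generator $s_i$ for each facet of $P$, with relations $s_i^2=1$ and $(s_is_j)^m=1$ whenever two facets meet at an angle $\frac\pi m$. Let $s_i$ send a chamber to its neighbour across the $i$-th facet. By admissibility the relations hold, and we get a right action of $U$ on the set of chambers. It is transitive since $M$ is a connected manifold. Let $\Gamma$ be the stabiliser of a chamber, so that the chambers are indexed by $\Gamma\backslash U$.

For $x\in P$, let $U_x$ be the subgroup generated by the reflections in the facets containing $x$. The $2$-skeleton does not locally disconnect the manifold $M$. Therefore two chambers share their point over $x$ if and only if they lie in the same $U_x$-orbit. Thus $M$ is obtained from $(\Gamma\backslash U)\times P$ by identifying $(\Gamma g,x)$ with $(\Gamma gu,x)$ for all $u\in U_x$. The quotient $\matH^4/\Gamma$ has the very same description.
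\end{proof}

\subsection{Three Euclidean quotients}
Let $N>100$ be an odd integer. The reflections in the facets of the cube $C_N=[-N,N]^4$ generate a subgroup $W_N<W$, which is normalised by $-\id\in W$. We set
$$G_N^+=\{w\in W_N:\det w=1\},\qquad G_N^-=G_N^+\cup\{-w:\ w\in W_N,\ \det w=-1\}.$$
The quotient $\matR^4/G_N^+$ is the double of $C_N$, that is, $S^4$. The group $G_N^-/G_N^+$ acts on it by exchanging the two cubes via $y\mapsto-y$. This is the antipodal map, so $\matR^4/G_N^-=\matRP^4$.

A \emph{base group} $G$ is one of the groups $G_N^\pm$, or the trivial group. We denote by $\Sigma\subset\matR^4$ the set of points with non-trivial stabiliser in $G$. For $G=G_N^\pm$ this is the $2$-skeleton of the tessellation of $\matR^4$ by copies of $C_N$. The stabiliser of a point in the interior of one of its squares is generated by the half-turn about that square.

\subsection{Branched coverings}
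All our branched coverings are PL, have finite degree, and are branched over a properly embedded locally flat surface. We only use \emph{simple} ones, whose local degrees are $1$ or $2$.

\begin{prop} \label{branched:prop}
Let $G$ be a base group and $p\colon M\to\matR^4/G$ a simple covering branched over a surface contained in $K/G$. Then $M$ is PL homeomorphic to $\matH^4/\Gamma$ for a subgroup $\Gamma<U$ of index $[W:G]\cdot\deg p$.
\end{prop}
\begin{proof}
The projection $\matR^4\to A=P$ defines a $P$-tessellation of $\matR^4$. It has $d=1$ and $m=2$ at the green ridges, and $d=m$ at all the others. It descends to $\matR^4/G$, where each $d$ is replaced by one of its divisors.

By invariance of domain, the branch surface is a union of $2$-cells of $K/G$, and these are green ridges. Hence $p$ is an ordinary covering over each open cell, and the tessellation lifts to $M$. Away from the branch surface the numbers $d$ do not change. Over the branch surface we get $d\in\{1,2\}$ and $m=2$. The lifted tessellation is admissible, and Proposition \ref{admissible:prop} applies.
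\end{proof}

\section{Surfaces} \label{surf:section}
Surfaces have no boundary, and may be disconnected or non-orientable. The aim of this section is the following result.

\begin{teo} \label{surface:teo}
Let $X$ be $S^4$, $\matRP^4$ or $\matR^4$, and let $F_0\subset X$ be a properly embedded locally flat PL surface. There are a base group $G$ and a PL homeomorphism $X\to\matR^4/G$ that sends $F_0$ into $K/G$.
\end{teo}

We first make the surface almost flat, then move it to $Y^2$, and finally push it into $K$. The set $\Sigma$ matters only for $\matRP^4$, since a surface in $S^4$ may be placed in the interior of one cube. A reader interested in orientable four-manifolds may ignore $\Sigma$ and the crossings defined below.

\subsection{Almost flat surfaces}
We need two standard facts about piecewise differentiable (PD) homeomorphisms.
\begin{itemize}
\item[(S1)] In a smooth four-manifold with a compatible triangulation, a properly embedded locally flat PL surface is sent to a smooth one by some PD self-homeomorphism. This may be chosen to be the identity near any closed set around which the surface is already smooth \cite{Wa, HM}.
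\item[(S2)] If $\Phi_0,\Phi_1$ are PD homeomorphisms from two PL pairs onto the same smooth pair (manifold, submanifold), then the PL pairs are PL homeomorphic. The homeomorphism may be chosen to agree with $\Phi_1^{-1}\Phi_0$ near any closed set around which the latter is PL. This is Whitehead's uniqueness theorem, see \cite[Section 10]{Mu}.
\end{itemize}
We apply them to the smooth manifold $(\matR^4\setminus\Sigma)/G$. Let us say that a homeomorphism onto $\matR^4/G$ is \emph{regular} if it is PL near the preimage of $\Sigma/G$ and PD elsewhere.

\begin{defn}
Let $F\subset\matR^4$ be a $G$-invariant properly embedded smooth surface. The points of $F\cap\Sigma$ are its \emph{crossings}. We say that $F$ is \emph{$\varepsilon$-flat} if the following hold:
\begin{enumerate}
\item the nearest point projection $\rho$ onto $F$ is defined and smooth on the $50$-neighbourhood of $F$, with second derivatives bounded by $\varepsilon$;
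\item every point of $F$ within distance $50$ of $\Sigma$ is within distance $50$ of a crossing;
\item in the ball of radius $100$ about a crossing $z$, the sets $\Sigma$ and $F$ are two affine planes, each the orthogonal complement of the other;
\item if $a,b$ are the two coordinates of $z$ in the directions of $\Sigma$, then $a$, $b$, $a+b$ and $a-b$ all have distance at least $\frac15$ from $\matZ$.
\end{enumerate}
\end{defn}

By (1), within distance $40$ of any of its points, $F$ is the graph of a function on the tangent plane whose $C^1$-norm is $O(\varepsilon)$.

\begin{lemma} \label{flat:lemma}
Let $X$ and $F_0$ be as in Theorem \ref{surface:teo}. For every $\varepsilon>0$ there are a base group $G$, an $\varepsilon$-flat surface $F$, and a regular homeomorphism $(X,F_0)\to(\matR^4/G,F/G)$.
\end{lemma}
\begin{proof}
Suppose first that $X$ is closed, and identify it with $\matR^4/G_N^\pm$. By general position, $F_0$ meets the image of $\Sigma$ transversely at finitely many points, all in the interiors of the squares. Taking $N$ large and performing a PL isotopy, we arrange that these points have coordinates $(a,b)\equiv(\frac15,\frac25)$ modulo $\matZ^2$, and that near each of them $F_0$ is the image of the plane orthogonal to the square. We smooth the rest of $F_0$ by (S1) and take its preimage in $\matR^4$.

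We now dilate $\matR^4$ by a factor $k\equiv1\pmod{10}$. This conjugates $G_N^\pm$ to $G_{kN}^\pm$, preserves (4), and divides the second derivatives of $\rho$ by $k$. Since $F_0$ is compact, (1), (2) and (3) hold when $k$ is large.

If $X=\matR^4$ we take $G$ trivial, and only (1) must be arranged. Smooth the surface and choose concentric spheres transverse to it, with radii tending to infinity. After an isotopy, the surface is a radial cone in a neighbourhood of a thin closed shell around each sphere. Apply a radial diffeomorphism which is the dilation by $k_0$ inside the first shell, and by $k_j$ between the $j$-th shell and the next one. Radial maps preserve cones, and the cone over a fixed smooth link satisfies (1) far from the origin. It therefore suffices to choose $k_0<k_1<\ldots$ with each $k_j$ large in terms of the compact piece that it dilates and of the links that bound this piece.
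\end{proof}

\subsection{Surfaces in the $2$-skeleton}
Let $F^*\subset Y^2$ be a surface which is a union of triangles. The link in $F^*$ of one of its vertices $v$ is a simple closed edge path $\gamma_v\subset L_v$.

\begin{defn}
The surface $F^*$ is \emph{good} for the base group $G$ if it is $G$-invariant and the following hold:
\begin{itemize}
\item no edge or triangle of $F^*$ is preserved by a non-trivial element of $G$;
\item each $\gamma_v$ bounds a disc $\Delta_v\subset L_v$ made of squares, and these discs can be chosen equivariantly;
\item the stabiliser of a vertex $v\in F^*$ is either trivial, or generated by a half-turn which acts on $\Delta_v$ as a rotation.
\end{itemize}
\end{defn}

The next proof adapts Whitney's triangulation of a submanifold \cite[Chapter IV]{Wh}; see \cite{BHV} for a related statement about the cubic lattice. It works here because the cross-polytope is a \emph{simplicial} polytope, so that the vertices of $\dual$ may be perturbed freely.

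\begin{lemma} \label{approx:lemma}
There is an $\varepsilon>0$ such that, for every base group $G$ and every $\varepsilon$-flat surface $F$, there are a good surface $F^*$ and a regular homeomorphism $(\matR^4/G,F^*/G)\to(\matR^4/G,F/G)$.
\end{lemma}
\begin{proof}
Fix $0<\delta<\frac1{100}$ so small that, whenever the vertices of $\dual$ are moved by at most $\delta$, the convex hulls of the vertices of its cells form a tessellation isomorphic to $\dual$. Then fix $0<\eta<\frac1{10}$ such that $25$ slabs of width $4\eta$ cannot cover a ball of radius $\delta$. We take $\varepsilon$ small with respect to these constants.

\medskip
\emph{Step 1: the crossings.} Let $z$ be a crossing. Since $N$ is odd, after permuting the coordinates and translating by $2\matZ^4$ we have $z=(1,1,a,b)$ with $|a|,|b|\leqslant\frac45$. The points $(1,1,\pm1,\pm1)$ are two pairs of opposite vertices of the cross-polytope of $\dual$ centred at $(1,1,0,0)$. Hence $z$ lies in the interior of this cross-polytope, which we call $\sigma_z$, at a definite distance from its boundary.

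Near $z$, the surface $F$ is the plane $\{y_3=a,\ y_4=b\}$. The edges of $\dual$ project to the $(y_3,y_4)$-plane inside the lines $y_3\in\matZ$, $y_4\in\matZ$ and $y_3\pm y_4\in\matZ$. By (4), they have distance greater than $\frac1{10}$ from the plane $\{y_3=a,\ y_4=b\}$.

\medskip
\emph{Step 2: moving the edges away from $F$.} Call a vertex of $\dual$ \emph{movable} if it is within distance $10$ of $F$ and farther than $20$ from every crossing. The other vertices stay where they are. By Step 1, they and the edges joining them have distance greater than $\eta$ from $F$.

By (2) and (3), a movable vertex is farther than $10$ from $\Sigma$. As $N>100$, every non-trivial element of $G$ displaces it by more than $3$. So it has trivial stabiliser and is not adjacent to any vertex in its own orbit. We place the orbits of movable vertices one at a time, keeping all the placed vertices at distance at least $\eta$ from $F$.

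Let $x$ represent the next orbit, and let $E$ be the affine plane tangent to $F$ at $\rho(x)$. Each neighbour $y$ of $x$ that is already placed has distance at least $\eta/2$ from $E$, and spans a hyperplane with $E$. Add to these one more hyperplane containing $E$. We move $x$ by at most $\delta$, to a point $x'$ at distance at least $2\eta$ from all these hyperplanes, and we move its orbit accordingly. Then $x'$ has distance at least $\eta$ from $F$.

Project along $E$ onto an orthogonal plane. The images of $E$, $y$ and $x'$ span a triangle of area at least $\eta^2/2$, and $|x'-y|<3$. The segment $x'y$ therefore has distance at least $\eta^2/3$ from $E$, and at least $\eta^2/4$ from $F$. We end up with a $G$-invariant tessellation $\dual'$, isomorphic to $\dual$, whose $1$-skeleton has distance at least $\eta^2/4$ from $F$.

Suppose that a cell $\tau$ of $\dual'$ meets $F$ and is preserved by some $g\neq1$. Its barycentre lies in $\Sigma$ and within distance $3$ of $F$, hence within distance $3$ of a crossing $z$. So $\tau$ has not been moved, and $g$ is the half-turn fixing $z$. The set $\tau\cap F$ is convex and $g$-invariant, and thus contains $z$. We conclude that $\tau=\sigma_z$.

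\medskip
\emph{Step 3: the dual surface.} Let $\sigma$ be a $4$-cell of $\dual'$ that meets $F$, and let $E$ be the plane tangent to $F$ at a point of $\sigma\cap F$. It has distance at least $\eta^2/5$ from the edges of $\sigma$. A plane that misses the edges of $\sigma$ is transverse to all its faces. Up to translations, the pairs $(\sigma,E)$ satisfying our bounds vary in a compact family. Since transversality is an open condition, the following holds when $\varepsilon$ is small enough:
\begin{itemize}
\item[($*$)] a face $\tau$ of $\sigma$ meets $F$ if and only if it meets $E$, and in that case $\tau\cap F$ contains a point $p_\tau$ whose distance from $\partial\tau$ is bounded below by a positive constant depending only on $\delta$ and $\eta$.
\end{itemize}
Let $F^*$ be the union of the cells of $Y$ dual to those cells of $\dual'$ that meet $F$. It lies in $Y^2$, because $F$ misses the $1$-skeleton of $\dual'$. By ($*$), the faces of $\sigma$ that meet $F$ correspond to the faces of the convex polygon $\sigma\cap E$. Hence the link $\gamma_v$ of the vertex $v$ dual to $\sigma$ is a circle, and $F^*$ is a surface.

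Choose a hyperplane $H\supset E$ that contains no vertex of $\sigma$. The cells of $L_v$ dual to the proper faces of $\sigma$ that meet $H$ form a subcomplex $S_v$ containing $\gamma_v$. This subcomplex is the dual cellulation of the boundary of the $3$-polytope $\sigma\cap H$, and
$$(S_v,\gamma_v)\cong(\partial\sigma\cap H,\ \partial\sigma\cap E).$$
So $S_v$ is a sphere, and we let $\Delta_v$ be one of the two discs into which $\gamma_v$ cuts it. If $\sigma=\sigma_z$, the half-turn preserves $H$ and acts on it as the rotation about the line through $z$ orthogonal to $E$. It therefore rotates each of the two discs. We choose $\Delta_v$ for one vertex in each orbit and extend equivariantly. By the last paragraph of Step 2, the surface $F^*$ is good.

\medskip
\emph{Step 4: the homeomorphism.} Choose the points $p_\tau$ of ($*$) equivariantly, with $p_{\sigma_z}=z$. If $\tau$ misses $F$, let $p_\tau$ be its barycentre. These points define a derived subdivision of $\dual'$, whose simplices vary in a compact family of non-degenerate shapes. The natural simplicial isomorphism from the barycentric subdivision of $\dual$ to this one is an equivariant PL homeomorphism $j$ of $\matR^4$. It sends $F^*$ to the full subcomplex $F'$ spanned by the points $p_\tau\in F$.

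On $F'$ consider the map $u=\rho-\id$. It vanishes at the vertices and its second derivatives are bounded by $\varepsilon$, so its $C^1$-norm on each triangle is $O(\varepsilon)$. Fix a smooth function $\chi$ on $[0,1]$ that vanishes near $0$ and has $\chi(1)=1$. A simplex that meets $F'$ is the join of a simplex $s\subset F'$ and of a simplex $s'$ disjoint from $F'$, and we set
$$u\big(\lambda x+(1-\lambda)x'\big)=\chi(\lambda)\,u(x)\qquad\text{for } x\in s,\ x'\in s',\ \lambda\in[0,1].$$
On the remaining simplices we set $u=0$. The map $u$ is continuous, and on each closed simplex it is smooth with derivative $O(\varepsilon)$. Hence $\id+u$ is an equivariant PD homeomorphism of $\matR^4$. It is the identity near $\Sigma$, where $F$ is affine.

This homeomorphism sends $F'$ into $F$. The image is closed, and it is open in $F$ by invariance of domain. It meets every component of $F$: each component meets some $4$-cell $\sigma$, and then contains $p_\sigma$ because $F$ has a single sheet near $\sigma$. So the image is $F$, and $(\id+u)\circ j$ descends to the required homeomorphism.
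\end{proof}

\subsection{Pushing a surface into $K$}
Let $S$ be a locally flat surface in a PL four-manifold, and $b$ a PL $3$-ball such that $b\cap S$ is a disc in $\partial b$. To \emph{push $S$ across $b$} is to replace this disc with the complementary disc of $\partial b$. This is a cellular move, and it is realised by an ambient PL isotopy supported near $b$, see \cite[Chapter 4]{RS}. Note that $b$ is automatically locally flat, because every PL disc or $2$-sphere in $S^3$ is unknotted.

\begin{lemma} \label{push:lemma}
Let $F^*$ be a good surface such that $F^*/G$ is locally flat. Then $F^*/G$ is ambient PL isotopic in $\matR^4/G$ to a surface contained in $K/G$.
\end{lemma}
\begin{proof}
We perform three rounds of pushes. Each round uses a $G$-invariant, locally finite family of pairwise disjoint balls. We describe them in $\matR^4$ and pass to the quotient at the end.

\medskip
\emph{Triangles.} For every triangle $t\subset F^*$ choose an octahedron $O_t\supset t$, equivariantly. The brick $b(t,O_t)$ meets $F^*$ in its base $R(t)$. We push $F^*$ across all these bricks and get a surface $F_1$.

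\medskip
\emph{Edges.} An edge $e\subset F^*$ lies in two triangles $t,t'$ of $F^*$. Let $O_e$ be the unique octahedron containing both. The base of $b(e,O_e)$ is $R(e)\cap(t\cup t')$, which is contained in $F_1$. The brick meets $F_1$ in this base, in the rectangle $\big(R(e)\cap R(t)\big)\times[0,1]$ if $O_t=O_e$, and in the analogous rectangle for $t'$ if $O_{t'}=O_e$. The rectangles are disjoint and each is attached to the base along one side, so the intersection is a disc in $\partial b(e,O_e)$. We push $F_1$ across all these bricks and get a surface $F_2$.

\medskip
\emph{Vertices.} Let $v$ be a vertex of $F^*$. The boundary of a brick $b(v,O)$ consists of its base and of a complementary disc $Q(O)$. As $O$ varies, the discs $Q(O)$ are the squares of a copy of $L_v$, and the union of the bricks $b(v,O)$ is a cone over this copy with apex $v$. We regard $\gamma_v$ and $\Delta_v$ as lying in this copy. The cone
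$$B_v=v*\Delta_v$$
is then a $3$-ball made of bricks, with boundary $(v*\gamma_v)\cup\Delta_v$. We claim that $B_v\cap F_2$ is a disc in $\partial B_v$.

The surface $F^*$ meets $v*L_v$ in $v*\gamma_v$. The first two rounds have added to this intersection one \emph{flap} for each edge or triangle $c$ of $F^*$ containing $v$, namely
$$\beta_c\times[0,1]\subset Q(O_c),\qquad\text{where }\ \beta_c=R(v)\cap R(c)\cap F^*.$$
The arcs $\beta_c$ subdivide $\gamma_v$, and their endpoints lie in the interiors of the edges of $\gamma_v$. If the square $Q(O_c)$ is not in $\Delta_v$, the flap meets $B_v$ only in $\beta_c$. Otherwise the flap is contained in $\Delta_v$, and we call it \emph{inner}.

Two inner flaps can meet only if their arcs have a common endpoint $x$. The edge of $\gamma_v=\partial\Delta_v$ through $x$ lies in exactly one square of $\Delta_v$. Hence the two flaps lie in the same square, and they share the whole side $x\times[0,1]$. The union of the inner flaps is therefore a product $J\times[0,1]$, where $J$ is either $\gamma_v$ or a union of disjoint arcs in it, and this product meets $v*\gamma_v$ exactly in $J\times0$. It follows that
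$$B_v\cap F_2=(v*\gamma_v)\cup\big(J\times[0,1]\big)$$
is a disc, as claimed. We push $F_2$ across all the balls $B_v$ and get a surface $F_3$.

\medskip
The three rounds have removed all the regions of all the triangles of $F^*$. Everything that was added lies in the boundary of a brick, outside the interior of its base. Hence $F_3\subset K$.

Finally, a ball with trivial stabiliser embeds in $\matR^4/G$. Any other ball is some $B_v$ preserved by a half-turn $g$ that rotates $\Delta_v$. Then $B_v/g$ is a cone over the disc $\Delta_v/g$, hence a $3$-ball. The involution $g$ rotates the sphere $\partial B_v$, so $(B_v\cap F_2)/g$ is a disc in the boundary of $B_v/g$. All the pushes thus descend to pushes in $\matR^4/G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface:teo}]
Take $\varepsilon$ from Lemma \ref{approx:lemma}. Lemma \ref{flat:lemma} gives $G$ and $F$, and Lemma \ref{approx:lemma} gives a good surface $F^*$. Both $(X,F_0)$ and $(\matR^4/G,F^*/G)$ are sent onto $(\matR^4/G,F/G)$ by regular homeomorphisms, so they are PL homeomorphic by (S2). In particular $F^*/G$ is locally flat, and Lemma \ref{push:lemma} moves it into $K/G$.
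\end{proof}

\section{Four-manifolds} \label{four:section}
We collect in one statement the representation theorems that we need.

\begin{teo} \label{cover:teo}
A PL four-manifold $M$ is a simple covering of $X$, branched over a properly embedded locally flat PL surface, in each of the following cases:
\begin{enumerate}
\item $M$ is closed and orientable, and $X=S^4$, with degree $5$ \cite{IP};
\item $M$ is closed and non-orientable, and $X=\matRP^4$, with degree $5$ or $6$ \cite{BPZ};
\item $M$ is open, orientable and has one end, and $X=\matR^4$, with degree $5$ \cite{PZ}.
\end{enumerate}
\end{teo}

\subsection{Proof of Theorems \ref{main:teo} and \ref{open:teo}}
The lattice $U$ is cocompact, and it is arithmetic by Proposition \ref{arith:prop}. Let $M$ be as in either theorem, with the PL structure induced by its smooth structure. Theorem \ref{cover:teo} gives a simple covering $M\to X$ branched over a surface $F_0$. By Theorem \ref{surface:teo} we may identify $X$ with $\matR^4/G$, for some base group $G$, in such a way that $F_0\subset K/G$. By Proposition \ref{branched:prop}, the manifold $M$ is PL homeomorphic to $\matH^4/\Gamma$ for some $\Gamma<U$. If $M$ is closed, then $G=G_N^\pm$ has finite index in $W$, and so $\Gamma$ has finite index in $U$. \qed

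\subsection{Consequences}
To prove Corollary \ref{finite:cor}, write $M=\matH^4/\Gamma$. By Selberg's lemma, $\Gamma$ has a torsion-free, orientation-preserving normal subgroup $\Gamma'$ of finite index. Then $M$ is the quotient of the hyperbolic manifold $\matH^4/\Gamma'$ by the finite group $\Gamma/\Gamma'$.

For Corollary \ref{exotic:cor}, recall that in dimension four a PL structure determines a smooth structure up to diffeomorphism \cite{HM}. It then suffices to apply Theorem \ref{main:teo} to an infinite family of homeomorphic and pairwise non-diffeomorphic closed four-manifolds, such as the homotopy K3 surfaces of \cite{FS}.

\begin{rem}
The prism cannot be replaced in Theorem \ref{main:teo} by a compact right-angled polytope, such as the $120$-cell. Let $\Gamma$ be an orientation-preserving finite-index subgroup of the reflection group of such a polytope, and take $\Gamma'$ as above. The signature of $\matH^4/\Gamma$ is the average of the $g$-signatures of $\matH^4/\Gamma'$ over $g\in\Gamma/\Gamma'$. The identity contributes zero, as $\matH^4/\Gamma'$ is hyperbolic. Every other $g$ with fixed points is an involution, whose fixed surfaces are totally geodesic and hence have flat normal bundle. By the $G$-signature theorem \cite{AS} all the contributions vanish. So only manifolds of signature zero arise in this way.
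\end{rem}

\begin{thebibliography}{99}
\bibitem{Gr} \textsc{M.~Gromov}, \emph{Manifolds: where do we come from? What are we? Where are we going?}, in ``The Poincar\'e Conjecture,'' Clay Math. Proc. \textbf{19} (2014), 81--144.
\end{thebibliography}

\end{document}
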